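# Classification and stability of gapped spin and fermion chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify finite-range interacting spin and fermion chains with a unique gapped ground state, for any finite on-site symmetry group, unitary or antiunitary. Two such Hamiltonians are joined by a uniformly gapped path of symmetric finite-range Hamiltonians if and only if their half-chain indices agree. No ancillas are added, and neither frustration-freeness nor a matrix product structure is assumed. In particular, interacting superconducting chains have exactly two phases in class D, two in class DIII and eight in class BDI. We also prove that a unique gapped ground state of a translation-invariant chain is always stable under small extensive perturbations, and we characterize stability without translation invariance.

## 1. Results

### 1.1 Setting

Let $\mathfrak h=\mathfrak h^0\oplus\mathfrak h^1$ be a graded Hilbert space of finite dimension $d\ge2$. Either $\mathfrak h^1=0$ (a spin chain) or $\dim\mathfrak h^0=\dim\mathfrak h^1$ (a fermion chain). Let $\mathcal A$ be the graded tensor product of copies of $\operatorname{End}\mathfrak h$ over $\mathbb Z$, with subalgebras $\mathcal A_X$ for $X\subset\mathbb Z$. Put
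$$\|a\|_{x,k}=\|a\|+\sup_{r\ge0}(1+r)^k\operatorname{dist}(a,\mathcal A_{[x-r,x+r]}).$$
An element is *almost local* if these norms are finite for all $k$.

An *interaction* is a family $\Phi=(\Phi_x)$ of even self-adjoint elements with $\|\Phi\|_k:=\sup_x\|\Phi_x\|_{x,k}<\infty$ for all $k$. It has *range* $R$ if $\Phi_x\in\mathcal A_{[x-R,x+R]}$ for all $x$. Write $\delta_\Phi(a)=\sum_x[\Phi_x,a]$. A state $\omega$ is a *ground state* if $\omega(a^*\delta_\Phi(a))\ge0$ for all local $a$. It has *gap* $\gamma>0$ if
$$\omega(a^*\delta_\Phi(a))\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big)$$
for all local $a$. Both inequalities extend to almost local $a$ by continuity.

Let $G$ be a finite group, $G_u$ a subgroup of index at most two, and $z\in G_u$ an element central in $G$ with $z^2=1$. In a *representation*, $G_u$ acts unitarily, the other elements act antiunitarily, and $z$ defines the grading. Actions on algebras follow the same convention. We assume that $\mathfrak h$ is a representation in which no $g\ne1$ acts as a scalar. Thus $z$ is fermion parity, and $z=1$ for spin chains. "No symmetry" means $G=\langle z\rangle$.

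Let $\mathcal G$ be the set of finite-range interactions with $G$-invariant terms whose ground state is unique and gapped. That state is invariant, and it is pure [BR, Theorem 5.3.37]. A *gapped path* is a family $\Phi(s)\in\mathcal G$, $s\in[0,1]$, such that each $\Phi_x(s)$ is continuous in $s$, with a common range, norm bound and gap.

The index, defined in Section 3, takes values in
$$\mathcal I(G)=H^2(G,U(1))\ \sqcup\bigsqcup_{G_0}H^2(G_0,U(1)).$$
Here $G_0$ runs over the index-two subgroups not containing $z$, and antiunitary elements act on $U(1)$ by conjugation. It is a form of the index of Ogata and Bourne–Ogata [O2, BO].

### 1.2 Theorems

**Theorem 1 (classification).** The index maps $\mathcal G$ onto $\mathcal I(G)$. Two elements of $\mathcal G$ are joined by a gapped path if and only if they have the same index. If their gaps are $\gamma_0,\gamma_1$, the path can be chosen piecewise smooth, uniformly in $x$, with gap $\frac12\min(\gamma_0,\gamma_1,\frac12)$.

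| System | $G$ | Phases |
|---|---|---|
| spins, no symmetry | trivial | 1 |
| spins with symmetry | $G$ | $H^2(G,U(1))$ |
| class D | $\langle z\rangle$ | 2 |
| class DIII | $\langle T\rangle$, $T^2=z$ | 2 |
| class BDI | $\langle z\rangle\times\langle T\rangle$, $T^2=1$ | $4+2+2=8$ |

Here $T$ is antiunitary. In class D the index is the Majorana number $\mathcal N_\sigma$ of Mazhar and Shapiro [MS].

The *hull* of a finite-range interaction is the set of termwise limits of its translates.

**Theorem 2 (stability).** Let $\Phi$ have finite range and a unique ground state, with gap $\gamma$. The following are equivalent.

* **(a)** Every interaction in the hull of $\Phi$ has a unique ground state.
* **(b)** For every interaction $V$ with $\|V\|_{300}$ sufficiently small, $\Phi+V$ has a unique ground state, with gap $\gamma/2$.
* **(c)** For every interaction $V$ with $\|V\|_{300}$ sufficiently small, $\Phi+V$ has a unique ground state, and it is gapped.

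In particular, (b) holds whenever $\Phi$ is translation invariant or periodic.

The exponent 300 is not optimized.

Write $X^r$ for the $r$-neighbourhood of $X$. Call $\omega$ *clustering* if, for some $C_0$ and $\xi$,
$$|\omega(ab)-\omega(a)\omega(b)|\le\eta(r)\|a\|\|b\|,\qquad\eta(r)=C_0e^{-r/\xi},$$
whenever $X$ is a finite interval, $a\in\mathcal A_X$ and $b\in\mathcal A_{\mathbb Z\setminus X^r}$.

**Theorem 3 (clustering states).** Let $\omega$ be pure, even and clustering.

1. The entropies of finite intervals are uniformly bounded.
2. $\omega$ is the unique ground state, with gap $\frac12$, of an interaction $K$ with exponentially decaying tails satisfying $K_x\ge0$ and $\omega(K_x)=0$.
3. A locally generated automorphism carries $\omega$ to a product state or to the Kitaev chain state.

### 1.3 Previous results

The list of phases in Theorem 1 was found by Chen–Gu–Wen, Fidkowski–Kitaev and Schuch–Pérez-García–Cirac using matrix product states [CGW, FK, SPC]. Ogata constructed gapped paths for frustration-free chains with bounded ground-state degeneracy [O1]. For general gapped chains, the indices and their invariance under regular paths are due to Ogata and Bourne–Ogata [O2, BO], building on Matsui's split property [M].

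Beyond the frustration-free case, the completeness results I know of concern *states*.

* Ogata [O3] and Mazhar–Shapiro [MS] classify states under automorphisms that need not be locally generated.
* Kapustin–Sopenko–Yang [KSY] classify invertible spin states under locally generated automorphisms, allowing ancillas.
* De Roeck–Fraas–Carvalho [DFC] prove that every gapped ground state of a finite-range spin chain is a locally generated image of a product state.

These results do not produce gapped paths of finite-range Hamiltonians. The automorphisms have tails, and truncating the tails is an extensive perturbation of a frustrated Hamiltonian. Ogata [O2, §5] leaves open whether equivalence of the states implies equivalence of the Hamiltonians.

Stability of the gap is known for frustration-free models with local topological order [BHM, MZ, NSY2] and for free fermions [H2, DS]. Theorem 2 requires no such structure.

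To my knowledge Theorems 1 and 2 are new even for spin chains without symmetry. Theorem 3(1) is the infinite-volume fermionic version of the Brandão–Horodecki theorem [BH], conjectured in [MS, Appendix B]. Parts (2) and (3) assume no Hamiltonian. The paths in Theorem 1 need not be translation invariant, and their range depends on the endpoints.

The proof approximates $\omega$ by a symmetric commuting-projector model $Q$, and corrects $Q$ to an exact parent Hamiltonian $K$ of $\omega$. The interaction $(1-s)\Phi+sK$ tolerates perturbations of size proportional to $s$. Truncating $K$ also causes an error proportional to $s$, so one truncation works for the whole segment.

## 2. Clustering and Schmidt coefficients

For a pure even state $\omega$ we work in its GNS space $\mathcal H$, with cyclic vector $\Omega$ and parity operator $\Gamma$, where $\Gamma\Omega=\Omega$. By Kaplansky density, clustering extends to the von Neumann algebras of the regions involved, including half-lines.

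**Lemma 2.1 ([HK, NS]).** An even gapped ground state of a finite-range interaction is clustering. The constants depend only on the gap, the range and the norm bound.

*Proof.* We recall why no factor $|X|$ occurs. Take homogeneous contractions $a,b$ of mean zero. Let $F(t)$ be the expectation of the graded commutator of the time-evolved $a$ with $b$. In the interaction picture for the terms inside $X$, only terms crossing the two ends of $X$ start the Lieb–Robinson iteration. Hence $|F(t)|\le C(e^{v|t|}-1)e^{-r}$.

Also $F(t)=\int e^{-itE}d\mu(E)$, where $\mu$ has total variation at most 2, is supported in $|E|\ge\gamma$, and satisfies $\mu([\gamma,\infty))=\omega(ab)$. On this support,
$$\frac12+\frac1{2\pi}\int\frac{\sin tE}{t}e^{-t^2/r}dt$$
differs from $1_{E>0}$ by at most $e^{-\gamma^2r/4}$. Integrate against $\mu$ and split the time integral at $|t|=r/2v$. Both parts are exponentially small in $r$. ∎

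For the rest of this section $\omega$ is pure, even and clustering. Constants depend only on $d,C_0,\xi$. Let $\rho_X$ be the density matrix of $\omega$ on $\mathcal A_X$ and $S(X)$ its entropy. Let $m_X(\lambda)$ be the sum of the eigenvalues of $\rho_X$ smaller than $\lambda$.

Two observations deal with the grading. First, for disjoint finite $A,B$, the relative commutant of $\mathcal A_A$ in $\mathcal A_{A\cup B}$ is obtained from $\mathcal A_B$ by multiplying odd elements by the parity operator of $A$. This isomorphism preserves $\omega$, so the usual bipartite entropy inequalities apply.

Second, an even element of the commutant $\mathcal A_Y'$, for finite $Y$, lies in $\mathcal A_{Y^c}''$. To see this, approximate it by even local elements and average over the unitary group of $\mathcal A_Y$. Odd operators have zero expectation, so for an interval $X$,
$$|\omega(fc)-\omega(f)\omega(c)|\le\eta(r)\|f\|\|c\|\qquad(f\in\mathcal A_X\text{ even},\ c\in\mathcal A_{X^r}').\tag{1}$$

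**Proposition 2.2.** There are $C,c>0$ such that $m_X(\lambda)\le C\lambda^c$ for every finite interval $X$.

The second step of the proof uses saturation of mutual information, as in [H1, BH, C].

*Proof. Step 1.* Let $A$ be an interval and $B$ the union of the two adjacent intervals of length $r$. Write $\mathcal H=\mathcal H_A\otimes\mathcal H_B\otimes\mathcal H_C$. Put $I=S(A)+S(B)-S(A\cup B)$ and $\mu=e^{-r/2\xi}$.

Partition a homogeneous eigenbasis of $\rho_A$ as follows. Eigenvectors of weight at least $\mu$ are singletons. The others form groups of weight less than $2\mu$, all but at most one of weight at least $\mu$. This gives $n\le1+1/\mu$ even projections $f_i$ with weights $t_i=\omega(f_i)$.

Let $S(t)$ be the Shannon entropy of $(t_i)$, and let $S_i$ denote entropy in the pure state $f_i\Omega/\sqrt{t_i}$. Subadditivity and concavity give
$$\sum t_iS_i(C)\le\sum t_i\big(S_i(A)+S_i(B)\big)\le S(A)-S(t)+S(B).$$
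Since $S(C)=S(A\cup B)$, we get $S(t)\le I+\chi$, where $\chi=S(C)-\sum t_iS_i(C)$.

The quantity $\chi$ is the mutual information between the outcome $i$ and $C$. By (1), their joint state is within $n\eta(r)$ of the product of its marginals in trace norm. The Alicki–Fannes inequality [AF] gives $\chi\le4n\eta\log n+2h_2(n\eta)$, where $h_2$ is the binary entropy. Thus $\chi\le1$ for large $r$.

Moreover, $S(t)\ge m_A(\mu)\log(1/2\mu)$ and $S(A)\le S(t)+m_A(\mu)|A|\log d$. For large $r$ we conclude that
$$m_A(\mu)\le\frac{4\xi(I+1)}r,\qquad\text{and}\qquad S(A)\le(1+4\xi\log d)(I+1)\ \text{ if }|A|=r.\tag{2}$$

*Step 2.* Take two intervals $J_1,J_2$ of length $T=3^Nr_1$, with at least one site between them. Divide both into pieces of length $3^kr_1$, and let $\sigma_k$ be the total entropy of the pieces. Then $0\le\sigma_{k+1}\le\sigma_k\le2T\log d$. So $\sigma_k-\sigma_{k+1}\le2T(\log d)/N$ for some $k<N$.

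Put $r=3^kr_1$. Each $J_i$ contains three consecutive pieces whose total entropy exceeds that of their union by at most $6r(\log d)/N$. Fix $N$ and $r_1\ge16\xi$ sufficiently large. By the second bound in (2), the middle pieces $B_i\subset J_i$ satisfy $S(B_i)\le r/32\xi$.

Let $A$ be the interval between $B_1$ and $B_2$. For it, $I\le2S(B_1)+2S(B_2)\le r/8\xi$, so $m_A(\mu)\le3/4$. Thus $\rho_A$ has an eigenvalue at least $\mu_0=e^{-T/2\xi}$.

*Step 3.* Let $r\ge0$ now be arbitrary, and suppose $|X|>2r+2T$. Step 2 gives an interval $A$ with $A^r\subset X$ and $|X\setminus A|\le2r+2T$, and an even minimal projection $f\in\mathcal A_A$ with $\omega(f)\ge\mu_0$.

On $\mathcal A_X'$, the state of $f\Omega/\|f\Omega\|$ has rank at most $d^{2r+2T}$. By (1) it is within $\eta(r)/\mu_0$ of the state of $\Omega$, which has the same nonzero spectrum as $\rho_X$. Hence
$$m_X(\lambda)\le\lambda d^{2r+2T}+\eta(r)/\mu_0.$$
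This bound is trivial for shorter $X$. Choose $r=\lfloor\log(1/\lambda)/(4\log d)\rfloor$. ∎

Since $S(X)=\int_0^\infty m_X(e^{-u})\,du$, this proves Theorem 3(1).

**Corollary 2.3.** Let $p$ be the spectral projection of $\rho_{X^r}$ for $[\lambda,1]$, where $\lambda=e^{-r/2\xi}$. For every even contraction $a\in\mathcal A_X$,
$$\|(1-p)\Omega\|\le Ce^{-cr},\qquad\|ap\|\le\|a\Omega\|+Ce^{-cr}.$$

*Proof.* The first bound follows from Proposition 2.2. Let $v$ be a unit vector in the range of $p$. The Schmidt decomposition gives $b\in\mathcal A_{X^r}'$ with $\|b\|\le\lambda^{-1/2}$ and $b\Omega=v\otimes v'$, where $\|v'\|=1$. By (1), $\|av\|^2=\omega(a^*a\,b^*b)\le\|a\Omega\|^2+\eta(r)/\lambda$. ∎

## 3. Half-chain algebras and the index

A graded von Neumann algebra whose even central elements are scalars is either a factor or a sum of two factors exchanged by the grading. Every nonzero normal graded homomorphism from it is injective.

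A *superfactor* is a type I algebra of this kind with a $G$-action, graded by $z$. It is $B(K)$ or $B(K)\oplus B(K)$. Let $G_0$ be the stabilizer of a summand. Its action on that summand is implemented by a projective representation, whose class lies in $H^2(G_0,U(1))$. This defines the *index* of the superfactor in $\mathcal I(G)$. We use three facts.

**(F1)** A corner by a nonzero invariant projection has the same index. Every index is realized in finite dimension, by a twisted regular representation. Two finite-dimensional superfactors with equal index are complementary invariant corners of a third: choose equal cocycles and take the direct sum of the projective representations.

**(F2)** As a graded algebra, a finite-dimensional superfactor is a graded matrix algebra or $M_n\otimes\mathrm{Cl}_1$. The graded tensor product of two is again a superfactor. It is a factor exactly when both or neither of the two are factors [W].

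**(F3)** On a representation with parity $\Gamma$, split operators into even and odd parts and put $\operatorname{tw}(y)=y_0+i\Gamma y_1$. This is conjugation by $(1+i\Gamma)/\sqrt2$. It carries the graded commutant of a graded algebra onto its ordinary commutant.

If a superfactor $X$ acts unitally and equivariantly on a finite-dimensional representation $U$, its graded commutant $Y$ is a superfactor and $X\hat\otimes Y\cong\operatorname{End}U$. Indeed, if $X$ has two summands then $\Gamma$ makes their multiplicities equal. So $\dim X\cdot\dim X'=(\dim U)^2$ in both cases.

**Lemma 3.1.** Let $Y^-,Y^+$ be invariant von Neumann algebras on a representation $\mathcal K$. Suppose they graded-commute, generate $B(\mathcal K)$, and each has a nonzero finite-dimensional corner. Then they are superfactors and $(Y^+)'=\operatorname{tw}(Y^-)$. For nonzero even projections $e^\pm$ of finite rank in $Y^\pm$, multiplication gives an isomorphism
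$$e^-Y^-e^-\ \hat\otimes\ e^+Y^+e^+\cong B(e^-e^+\mathcal K).$$

*Proof.* An even central element of either algebra commutes with both, so it is scalar. The finite-dimensional corners then force type I.

The projection $e^+$ has central support 1, so $e^-e^+\neq0$. The multiplication map is injective by (F2). It is onto because the span of $Y^-Y^+$ is weakly dense.

Let $c\in(Y^+)'$. By (F3), $e^-ce^-$ agrees on $e^+\mathcal K$ with $\operatorname{tw}(y)$ for some $y\in e^-Y^-e^-$. Both commute with $Y^+$, so they are equal. Now let $e^-\uparrow1$. ∎

In this situation an invariant unit vector $\Psi$ has a Schmidt decomposition between $Y^+$ and $(Y^+)'$, taken in each central summand. Let $e^\pm(\lambda)$ project onto the Schmidt vectors of weight at least $\lambda$. These projections are canonical, hence invariant and in particular even. Thus $e^\pm(\lambda)\in Y^\pm$, and $e^-(\lambda)\Psi=e^+(\lambda)\Psi$.

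The two corners have dimension at most $\lambda^{-2}$. Since $\operatorname{tw}(y)\Psi=(y_0-iy_1)\Psi$, each element $y$ of either corner has a *mirror* $y^\sharp$ in the other, with
$$y^\sharp\Psi=y\Psi,\qquad\|y^\sharp\|\le2\lambda^{-1/2}\|y\|.\tag{3}$$

**Lemma 3.2.** Let $\omega$ be pure, invariant and clustering. Then Lemma 3.1 applies to $M^-=\mathcal A_{\le x}''$ and $M^+=\mathcal A_{>x}''$. Moreover, $\omega(e^\pm(\lambda))\to1$ as $\lambda\to0$, uniformly in $x$.

*Proof.* As above, the even centres are trivial. Fix $\epsilon<1/2$. By Proposition 2.2 there are projections $p_y\in\mathcal A_{(x,y]}$ of rank at most $D=D(\epsilon)$ with $\omega(p_y)\ge1-\epsilon$. Let $P\in M^+$ be a weak limit point as $y\to\infty$.

Taking traces gives $\|\sum a_ip_ya_i^*\|\le D\|\sum a_i^*a_i\|$ for $a_i\in\mathcal A_{(x,y]}$. By weak limits and Kaplansky density, the same inequality holds for $P$ and all $a_i\in M^+$.

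The projection $f=1_{[1/2,1]}(P)$ satisfies $f\le2P$ and $\omega(f)\ge1-2\epsilon$. If $fM^+f$ contains $n\times n$ matrix units $e_{ij}$, the choice $a_i=e_{1i}$ gives $n\le2D$. Since $M^+$ is a sum of at most two factors, $fM^+f$ is finite-dimensional and $f$ has rank at most $4D$ in $M^+$. The same argument applies to $M^-$. Finally, the Schmidt weights below $\lambda$ sum to at most $4D\lambda+2\epsilon$. ∎

Define $\operatorname{ind}\omega$ as the index of $\mathcal A_{>0}''$. The index of $\Phi\in\mathcal G$ is that of its ground state.

The number $\mathcal N_\sigma$ of [MS] is the parity of a unitary implementing the grading of the left half-chain. If $M^+$ is a factor, that unitary is the even operator $\Gamma\Gamma_+$, where $\Gamma_+\in M^+$ implements the grading of $M^+$. Otherwise it is the odd central unitary $1\oplus(-1)$ of $M^+$. So the two indices agree in class D.

## 4. Perturbation theory around a product state

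In this section $\mathcal B$ is a chain of graded matrix algebras $\mathcal B_j$. **All constants are independent of their dimensions.**

Fix even minimal projections $s_j\in\mathcal B_j$. Let $\varphi$ be the corresponding product state, with GNS vector $\Omega_0$. Put
$$n_j=1-s_j,\qquad N_\Lambda=\sum_{j\in\Lambda}n_j,\qquad q_\Lambda=1-\prod_{j\in\Lambda}s_j\le N_\Lambda.$$
Let $E_\Lambda$ be the conditional expectation onto $\mathcal B_\Lambda$ that evaluates $\varphi$ outside $\Lambda$. It is compression to $\mathcal B_\Lambda\Omega_0$, and it does not increase any norm $\|\cdot\|_{j,k}$.

A termwise continuous family of interactions $F(t)$, bounded in each norm, generates a flow $\frac d{dt}\alpha_t=\alpha_t\circ i\delta_{F(t)}$ [NSY1]. A *locally generated automorphism* (LGA) is a finite composition of such flows and their inverses. We need the following standard estimate.

**Lemma 4.1.** With $m=4k+5$ and $J=\sup_t\|F(t)\|_m$,
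$$\|\alpha_t^{\pm1}(a)\|_{j,k}\le C_k(1+J|t|)^{4k}\|a\|_{j,m}.$$
If generators converge termwise with uniform bounds in each norm, their flows converge pointwise in norm.

*Proof.* Let $\|a\|_{j,m}=1$. We estimate the distance from $\alpha_t^{\pm1}(a)$ to $\mathcal B_{[j-r,j+r]}$. The trivial bound suffices unless $r$ is large and $1+J|t|\le r^{1/4}$, so assume both.

Put $\rho=\lfloor r^{1/4}\rfloor$. Truncate $a$ and every $F_i$ to radius $\rho$, and discard the terms with $|i-j|>r-\rho$. The truncated evolution of the truncated $a$ stays in $\mathcal B_{[j-r,j+r]}$.

In Duhamel's formula, the truncations and the terms with $|i-j|>2r$ contribute at most $C(1+J|t|)r^{1-m/4}\le Cr^{-k}$. By the finite-range Lieb–Robinson bound, the other discarded terms contribute at most
$$CrJ|t|\sum_{n\ge r/4\rho}\frac{(C\rho J|t|)^n}{n!}.$$
This decays faster than any power of $r$, because $\rho J|t|\le r^{1/2}$. The last assertion follows from Duhamel's formula and dominated convergence. ∎

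Suppose $a=a^*$ and $a\Omega_0=0$. Then $E_X(a)\Omega_0=0$ for every $X$. Telescoping over $X=[j-r,j+r]$ gives
$$a=\sum_{r\ge0}c_r,\quad c_r=c_r^*\in\mathcal B_{[j-r,j+r]},\quad c_r\Omega_0=0,\quad\|c_r\|\le C_k\|a\|_{j,k}(1+r)^{-k}.\tag{4}$$
A self-adjoint $c\in\mathcal B_X$ that annihilates $\Omega_0$ equals $q_Xcq_X$, so $\pm c\le\|c\|N_X$. Hence, if all terms of an interaction $F$ annihilate $\Omega_0$,
$$\pm\sum_jE_\Lambda(F_j)\le C\|F\|_3N_\Lambda.\tag{5}$$

For an interaction $h$ and a finite interval $\Lambda$, define
$$H_\Lambda(h)=\sum_jE_\Lambda\big(h_j-\varphi(h_j)\big).$$
The series converges in norm, and $[H_\Lambda(h),a]=E_\Lambda\delta_h(a)$ for $a\in\mathcal B_\Lambda$. Thus $H_\Lambda(h)$ depends only on $\delta_h$. Moreover, $\varphi$ is a ground state of $h$ with gap $g$ exactly when $H_\Lambda(h)\ge gq_\Lambda$ for all $\Lambda$.

Call $h$ *coercive* if there is $c>0$ with $H_\Lambda(h)\ge cN_\Lambda$ for all $\Lambda$.

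**Lemma 4.2.** If $h$ is coercive, $\varphi$ is its only ground state.

*Proof.* Normalize $\varphi(h_j)=0$, and let $\psi$ be a ground state. Apply the ground-state inequality to $a_i=|\Omega_0\rangle\langle i|\in\mathcal B_\Lambda$ and sum over a homogeneous orthonormal basis. This gives $\sum_j\psi(E_{\Lambda^c}h_j-h_j)\ge0$. Hence
$$c\,\psi(N_\Lambda)\le\psi(H_\Lambda(h))\le\sum_j\psi(b_j),\qquad b_j=E_\Lambda h_j+E_{\Lambda^c}h_j-h_j.$$
The $b_j$ are uniformly almost local and satisfy $\varphi(b_j)=0$. Also $\|b_j\|\le C(1+\operatorname{dist}(j,\partial\Lambda))^{-2}$.

The right side is therefore bounded in $\Lambda$, so $\sum_j\psi(n_j)<\infty$. It follows that $\psi-\varphi$ tends to zero on windows of fixed length moving to infinity. The right side then tends to zero as $\Lambda\uparrow\mathbb Z$. Thus $\psi(n_j)=0$ for all $j$, and $\psi=\varphi$. ∎

The next proof uses quasi-adiabatic continuation [HW] and relative boundedness, as in [MZ, H2, DS]. We need the threshold to be *linear* in $c$.

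**Proposition 4.3.** For $g,J>0$ there is $\kappa(g,J)>0$ with the following property. Suppose $0<c\le1$ and, for all $\Lambda$,
$$\|h\|_{73}\le J,\qquad H_\Lambda(h)\ge gq_\Lambda,\qquad H_\Lambda(h)\ge cN_\Lambda,\qquad\|V\|_{73}\le\kappa c.$$
Then there is an LGA $\alpha$ such that $H_\Lambda(\alpha(h+V))\ge\frac12H_\Lambda(h)$ for all $\Lambda$. Here $\alpha$ acts termwise. Consequently $h+V$ has the unique ground state $\varphi\circ\alpha$, with gap $g/2$.

*Proof.* Normalize $\varphi(h_j)=\varphi(V_j)=0$ and take $\kappa\le1$. Fix $\Lambda$. Let $H_t=H_\Lambda(h+tV)$, with Heisenberg evolution $\tau^t_u$.

Choose a real Schwartz function $w$ of integral one whose Fourier transform is supported in $(-g/4,g/4)$. Put $\tilde w(u)=1_{u>0}-\int_{-\infty}^uw$ and
$$\mathcal J_t(a)=\int w(u)\tau^t_u(a)\,du,\qquad\mathcal D_j(t)=\int\tilde w(u)\tau^t_u(E_\Lambda V_j)\,du.$$
Integration by parts gives $i[H_t,\mathcal D_j]=\mathcal J_t(E_\Lambda V_j)-E_\Lambda V_j$. Let $\alpha_t$ be the flow generated by $-\mathcal D(t)$. Then
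$$\frac d{dt}\alpha_t(H_t)=\sum_j\alpha_t\mathcal J_t(E_\Lambda V_j).\tag{6}$$

Let $F_j(t)$ be the integral from $0$ to $t$ of the $j$-th term, minus its $\varphi$-expectation. Two applications of Lemma 4.1, with $k=3$ and $k=17$, give $\|F(t)\|_3\le C(g,J)\|V\|_{73}$.

Suppose $H_s$ has a simple ground state with gap at least $g/4$ for all $s\le t$. By the choice of $w$, each term in (6) at time $s$ commutes with the ground-state projection of $\alpha_s(H_s)$. First-order perturbation theory shows that this projection is constant, so it equals $|\Omega_0\rangle\langle\Omega_0|$. Hence $F_j(t)\Omega_0=0$.

For small $\kappa$, (5) now gives $\pm\sum_jF_j(t)\le\frac c2N_\Lambda\le\frac12H_0$. Since $\alpha_t(H_t)=H_0+\sum_jF_j(t)+\text{const}$, the gap of $H_t$ is at least $g/2$. By continuity of eigenvalues, the argument extends to $t=1$.

Let $\Lambda\uparrow\mathbb Z$. By Lemma 4.1 and dominated convergence, $\tau^t_u$, $\mathcal D_j(t)$, $\alpha_t$ and $F_j(1)$ converge in turn. Call the last two limits at $t=1$ simply $\alpha$ and $F_j$. Taking commutators with local elements gives $\delta_{\alpha(h+V)}=\delta_{h+F}$. The $F_j$ annihilate $\Omega_0$ and obey the same bound, so (5) proves the inequality. Lemma 4.2 gives uniqueness. ∎

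## 5. Valence-bond systems

These are graded versions of the fixed points in [CGW, SPC]. Divide the chain into blocks $I_j=(j\ell,(j+1)\ell]$. A *valence-bond system* of scale $\ell$ and size $D$ consists of the following data for each $j$:

* superfactors $L_j,R_j$ of dimension at most $D$;
* representations $W_j,U_j$, with equivariant isomorphisms $L_j\hat\otimes R_j\cong\operatorname{End}W_j$ and $R_j\hat\otimes L_{j+1}\cong\operatorname{End}U_j$;
* an invariant unit vector $\zeta_j\in W_j$;
* an equivariant isometry $v_j:U_j\to\mathfrak h^{\otimes I_j}$.

Its *index* is that of $R_0$. Put $p_j=v_jv_j^*$. Conjugation by $v_j$ is an isomorphism $\iota_j:R_j\hat\otimes L_{j+1}\to p_j\mathcal A_{I_j}p_j$. Define a homomorphism on $L_j\hat\otimes R_j$ by $\beta_j(a\otimes b)=\iota_{j-1}(a)\iota_j(b)$, and set
$$\Pi_j=\beta_j(|\zeta_j\rangle\langle\zeta_j|),\qquad Q_j=1-\Pi_j.$$
The $Q_j\in\mathcal A_{I_{j-1}\cup I_j}$ are commuting invariant projections. We regard $Q$ as an interaction on the original chain by assigning $Q_j$ to the site $j\ell$.

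**Lemma 5.1 (product frame).** Let $\ell$ be large in terms of $D$. There are mutually graded-commuting unital graded matrix subalgebras $\mathcal B_j\subset\mathcal A_{I_{j-1}\cup I_j}$ with $\mathcal A_{I_j}\subset\mathcal B_j\vee\mathcal B_{j+1}$, and even minimal projections $s_j\in\mathcal B_j$, such that
$$s_{j-1}s_js_{j+1}\le\Pi_j\le s_j.$$
In particular, $Q\in\mathcal G$ with gap 1.

*Proof.* This construction uses only the grading. By (F2), either all the $L_j,R_j$ are factors or none are. Write $\mathcal A_{I_j}=\tilde R_j\hat\otimes\tilde L_{j+1}$, with both algebras of that same kind, by cutting the block in the middle. In the non-factor case, write the middle site as $M_{d/2}\otimes\mathrm{Cl}_1\hat\otimes\mathrm{Cl}_1$ and cut between the Clifford factors.

For large $\ell$, the algebras $R_j$ and $L_{j+1}$ embed as corners of $\tilde R_j$ and $\tilde L_{j+1}$ by even projections. The resulting embedding of $\operatorname{End}U_j$ is implemented by a homogeneous isometry. Some homogeneous unitary of $\mathcal A_{I_j}$ carries this isometry to $v_j$; in the odd case we use $\dim\mathfrak h^0=\dim\mathfrak h^1$. Conjugate the factorization by that unitary. Then $\iota_j$ is the product of the two corner inclusions.

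Put $\mathcal B_j=\tilde L_j\hat\otimes\tilde R_j$ and $s_j=|\zeta_j\rangle\langle\zeta_j|$. Then $\Pi_j=1_{R_{j-1}}\,s_j\,1_{L_{j+1}}$, which gives the inequalities. They imply $\varphi(Q_j)=0$ and $H_\Lambda(Q)\ge N_\Lambda$. Now apply Lemma 4.2. ∎

In the next two proofs, $M_j^\pm$ are the half-chain algebras at the cut $j\ell$.

**Proposition 5.2 (approximation).** Let $\omega$ be pure, invariant and clustering, and let $\epsilon>0$. There is $D$ such that, for every sufficiently large $\ell$, some valence-bond system of scale $\ell$, size $D$ and index $\operatorname{ind}\omega$ satisfies $\|Q_j\Omega\|\le\epsilon$ for all $j$.

*Proof.* By Lemma 3.2, fix $\lambda$ so that the Schmidt projections $e_j^\pm=e_j^\pm(\lambda)$ satisfy $\|(1-e_j^\pm)\Omega\|\le\epsilon/6$ at every cut. We may assume $\epsilon<1$. Set
$$L_j=e_j^-M_j^-e_j^-,\quad R_j=e_j^+M_j^+e_j^+,\quad W_j=e_j^-e_j^+\mathcal H,\quad\Omega_j=e_j^\pm\Omega,\quad\zeta_j=\Omega_j/\|\Omega_j\|.$$
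Take $D=\lambda^{-2}$. The index is correct by (F1). Below, $\approx$ denotes an error that tends to zero as $\ell\to\infty$ at fixed $\lambda$, uniformly in $j$.

*Construction of $\iota_j$.* The algebra $O=L_j\hat\otimes R_{j+1}$ acts on $e\mathcal H$, where $e=e_j^-e_{j+1}^+$. It also acts on $W_j\otimes W_{j+1}$. In the second action, $\Omega_j\otimes\Omega_{j+1}$ is cyclic by (3), and it defines the functional $\sigma(a\otimes b)=\omega(a)\omega(b)$.

Let $\rho_\sigma,\rho_\omega\in O$ be the densities of $\sigma$ and $\omega|_O$ with respect to the normalized even trace. Both are invariant. We have $\rho_\sigma\ge\lambda^2$, and $\rho_\omega\approx\rho_\sigma$ by clustering. Hence the invariant vector
$$\Xi_j=\rho_\sigma^{1/2}\rho_\omega^{-1/2}\Omega\approx e\Omega$$
represents $\sigma$ exactly. So $o(\Omega_j\otimes\Omega_{j+1})\mapsto o\Xi_j$ is an equivariant unitary onto $O\Xi_j$.

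The algebras $O$ and $\mathcal A_{I_j}$ graded-commute and generate $B(e\mathcal H)$. By Lemma 3.1, $O\Xi_j=p_je\mathcal H$ for an invariant projection $p_j\in\mathcal A_{I_j}$. The graded commutant of $O$ on this space is $p_j\mathcal A_{I_j}p_j$. On $W_j\otimes W_{j+1}$ it is $R_j\hat\otimes L_{j+1}$. The unitary therefore induces an equivariant isomorphism $\iota_j$ between these algebras. Take $U_j=p_j\mathfrak h^{\otimes I_j}$, with $v_j$ the inclusion.

*The estimate.* Let $a\in L_j$ and $b\in R_j$ be homogeneous contractions. By construction, $\iota_j(b)\Xi_j=b^\sharp\Xi_j$ and $\iota_{j-1}(a)\Xi_{j-1}=a^\sharp\Xi_{j-1}$. With (3), this gives
$$\iota_j(b)e_{j+1}^+\Omega_j\approx e_{j+1}^+b\Omega,\qquad\iota_{j-1}(a)e_{j-1}^-\Omega_j\approx e_{j-1}^-a\Omega.$$
Put $E=e_{j-1}^-e_{j+1}^+$. Since $b$ graded-commutes with both $a$ and $\iota_{j-1}(a)$,
$$\beta_j(a\otimes b)E\Omega_j\approx E\,\iota_{j-1}(a)\,b\,\Omega=(-1)^{|a||b|}e_{j+1}^+\,b\,\iota_{j-1}(a)e_{j-1}^-\Omega_j\approx E\,ab\,\Omega.$$
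The dimensions are bounded, so linearity gives $\Pi_jE\Omega_j\approx E\Omega_j$. Finally, $\|E\Omega_j-\Omega\|\le\epsilon/2$. ∎

**Proposition 5.3 (three blocks determine the index).** Let $\omega$ be pure, invariant and clustering. Suppose that connected correlations between contractions in $\mathcal A_{\le0}$ and $\mathcal A_{>\ell}$ are at most $10^{-2}$. If a valence-bond system of scale $\ell$ satisfies $\|Q_0\Omega\|,\|Q_1\Omega\|\le10^{-3}$, then its index is $\operatorname{ind}\omega$.

*Proof.* Let $Y^+$ be the von Neumann algebra on $p_1\mathcal H$ generated by $\iota_1(L_2)$ and $p_1M_2^+$. Let $Y^-$ be the one on $p_{-1}\mathcal H$ generated by $\iota_{-1}(R_{-1})$ and $p_{-1}M_{-1}^-$. Both have nonzero finite-dimensional corners.

An even central element of $Y^+$ also commutes with $M_1^-$ and $\iota_1(R_1)$, so it is scalar. The same holds for $Y^-$. Both algebras commute with $\Pi_0$ and $\Pi_1$, and so act faithfully on $P\mathcal H$, where $P=\Pi_0\Pi_1$.

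Since $\Pi_j\beta_j(\cdot)\Pi_j\subset\mathbb C\Pi_j$, the algebras $Y^\pm$ generate $B(P\mathcal H)$. For the same reason,
$$\Pi_1M_0^+\Pi_1=\overline{\operatorname{span}}\ \iota_0(R_0)\,Y^+\,\Pi_1.\tag{7}$$

Apply Lemma 3.1 on $P\mathcal H$ to $\Psi=P\Omega/\|P\Omega\|$. Its state is within $4\cdot10^{-3}$ of $\omega$. Its connected correlations between contractions of $Y^-$ and $Y^+$ are thus at most $0.022$. Between $(Y^+)'=\operatorname{tw}(Y^-)$ and $Y^+$ they are at most $0.044$.

If no Schmidt weight of $\Psi$ exceeded $1/2$, some set of weights would have sum $t\in[1/3,2/3]$. The corresponding pair of projections would have connected correlation $t-t^2\ge2/9$, a contradiction. So exactly one weight exceeds $1/2$, and its projection $f\in Y^+$ is minimal and invariant.

By (7), the corner of $M_0^+$ by $f\Pi_1$ is equivariantly isomorphic to $R_0$. Now use (F1). ∎

**Lemma 5.4.** The multiplicity of each irreducible representation of $G$ in $\mathfrak h^{\otimes\ell}$ tends to infinity with $\ell$.

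*Proof.* For $1\ne g\in G_u$ we have $|\operatorname{tr}_{\mathfrak h}g|<d$. The character formula gives $\dim\operatorname{Hom}_{G_u}(U,\mathfrak h^{\otimes\ell})\to\infty$ for every nonzero $U$. If $G\neq G_u$, an antiunitary element acts on this space by an antilinear involution. Its fixed space is $\operatorname{Hom}_G(U,\mathfrak h^{\otimes\ell})$, whose real dimension therefore also tends to infinity. ∎

**Proposition 5.5.** Let $\ell$ be large in terms of $D$. If two valence-bond systems of scale $\ell$ and size $D$ have the same index, their interactions are joined by a piecewise smooth gapped path with gap 1. Their ground states are related by an LGA.

*Proof.* We place both systems inside a common one. The induction below moves charge mismatches to infinity, like the Eilenberg swindle in [KSY].

*Linking step.* Let $X$ be a finite-dimensional superfactor with complementary invariant corners $X^a=x_aXx_a$, $a=0,1$. Suppose $X^a\hat\otimes Y^a\cong\operatorname{End}U^a$ equivariantly. Form
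$$U=\bigoplus_{a=0,1}Xx_a\otimes_{X^a}U^a,$$
with inner product $\langle x\otimes u,x'\otimes u'\rangle=\langle u,x^*x'u'\rangle$ on each summand and the diagonal $G$-action. Let $Y$ be the graded commutant of $X$, and let $y_a\in Y$ project onto the summands.

By (F3), $X\hat\otimes Y\cong\operatorname{End}U$. Also $x_ay_aU=U^a$. This identifies $y_aYy_a$ with the graded commutant of $X^a$ on $U^a$, which is $Y^a$. In particular, $\dim Y\le4\max_a\dim Y^a$.

*The common system.* Label the two systems by $a=0,1$. By (F1), $R_0^0$ and $R_0^1$ are complementary corners of some $R_0$. Apply the linking step to the $U_0^a$ to get $L_1$ and $U_0$. Apply it to the $W_1^a$ to get $R_1$ and $W_1$. Continue in both directions.

We obtain $L_j,R_j,W_j,U_j$ of size $4D$ containing the data of both systems as corners. The vectors $\zeta_j^0,\zeta_j^1\in W_j$ are orthogonal. By Lemma 5.4, each $v_j^a$ extends to an equivariant isometry $\tilde v_j^a$ on $U_j$.

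Let $\tilde Q^a$ be the interaction of the enlarged system with data $(\zeta_j^a,\tilde v_j^a)$. Then $\tilde Q_j^a\le Q_j^a$, so the two interactions have the same ground state. In the product frame of $\tilde Q^a$, every interaction on the segment from $Q^a$ to $\tilde Q^a$ satisfies $H_\Lambda\ge N_\Lambda$. This segment is therefore a gapped path with gap 1.

*Rotations.* First rotate the bond vectors along $\cos t\,\zeta_j^0+\sin t\,\zeta_j^1$, $0\le t\le\pi/2$. Then use Lemma 5.4 to choose equivariant isometries $v_j'$ whose ranges are orthogonal to those of both $\tilde v_j^a$. Rotate $\tilde v_j^0$ to $v_j'$, and $v_j'$ to $\tilde v_j^1$, in the same way. At every stage we have a valence-bond system, so Lemma 5.1 applies.

The rotations are generated by the bounded, even, finite-range terms $i\beta_j(|\zeta_j^1\rangle\langle\zeta_j^0|-\text{h.c.})$ and $i(v_j'\tilde v_j^{a*}-\text{h.c.})$, up to sign. This proves the last assertion. ∎

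## 6. Proofs of Theorems 1 and 3

### 6.1 An exact parent Hamiltonian

Let $\omega$ be pure, invariant and clustering. Take a system from Proposition 5.2 and work in its product frame. An interaction on the original chain becomes an interaction in this frame by summing its terms over each block. Its $k$-th norm grows by at most a factor $C_k\ell$.

Fix $j$. Put $X_0=I_{j-1}\cup I_j$, and let $X_n$ be the $2^n\ell$-neighbourhood of $X_{n-1}$. Let $P_n\in\mathcal A_{X_n}$ be the projection of Corollary 2.3 for $X_{n-1}$ and $r=2^n\ell$. It is invariant. Define
$$K_j^{(0)}=Q_j,\qquad K_j^{(n)}=(1-P_n)K_j^{(n-1)}(1-P_n).$$
These are invariant positive contractions in $\mathcal B_{[j-2^{n+1},\,j+2^{n+1}]}$. For $n\ge1$, Corollary 2.3 gives
$$\|K_j^{(n)}\Omega\|\le Ce^{-c2^n\ell},$$
$$\|K_j^{(n)}-K_j^{(n-1)}\|\le2\|K_j^{(n-1)}P_n\|\le2\|K_j^{(n-1)}\Omega\|+2Ce^{-c2^n\ell}.$$
Thus $K^{(n)}$ converges in every norm $\|\cdot\|_k$ to an interaction $K$. It has exponential tails, $K_j\ge0$ and $K_j\Omega=0$. Moreover,
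$$\sup_n\|K^{(n)}-Q\|_{73}\le C'(\epsilon+e^{-c\ell}),\tag{8}$$
with $C'$ independent of $\epsilon$ and $\ell$.

We have $\|Q\|_{73}\le2$ and $H_\Lambda(Q)\ge N_\Lambda$. Choose first $\epsilon$ and then $\ell$ so that (8) is at most the absolute constant $\kappa(1,2)$ of Proposition 4.3. That proposition has two consequences.

* For each $n$, the segment from $Q$ to $K^{(n)}$ is a gapped path with gap $1/2$.
* There is an LGA $\alpha$ such that
$$H_\Lambda(\alpha(K))\ge\tfrac12N_\Lambda\quad\text{for all }\Lambda,\qquad\omega=\varphi\circ\alpha.\tag{9}$$

For the last equality, note that $\omega(a^*\delta_K(a))=\sum_j\omega(a^*K_ja)\ge0$. So $\omega$ is a ground state of $K$, and $\varphi\circ\alpha$ is the only one.

**Proof of Theorem 3.** Take $G=\langle z\rangle$. Part (1) was proved in Section 2, and part (2) follows from (9). By (9) and Proposition 5.5, any two pure even clustering states with equal index are related by an LGA. For spins there is only one index. For fermions, a product state and the Kitaev state realize the two indices [MS]. This proves part (3). ∎

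### 6.2 Proof of Theorem 1

*Equal indices give a path.* Let $\Phi\in\mathcal G$ have ground state $\omega$ and gap $\gamma$. By Lemma 2.1, Section 6.1 applies. Since $\omega=\varphi\circ\alpha$, we have $H_\Lambda(\alpha(\Phi))\ge\gamma q_\Lambda$. Put
$$h_s=\alpha\big((1-s)\Phi+sK\big),\qquad g=\min(\gamma,\tfrac12).$$
By (9),
$$H_\Lambda(h_s)\ge gq_\Lambda,\qquad H_\Lambda(h_s)\ge\tfrac s2N_\Lambda.$$
Also $\|h_s\|_{73}\le J$ for some $J$ independent of $s$. By Lemma 4.1, we can fix $n$ with
$$\|\alpha(K^{(n)}-K)\|_{73}\le\tfrac12\kappa(g,J).$$

For every $s\in(0,1]$, Proposition 4.3 now applies with $c=s/2$ and $V=s\,\alpha(K^{(n)}-K)$. Hence $(1-s)\Phi+sK^{(n)}$ has a unique ground state with gap $g/2$. At $s=0$ this holds by hypothesis. These interactions are symmetric and have a common finite range.

We have joined $\Phi$ to $K^{(n)}$, and $K^{(n)}$ to $Q$, by straight gapped paths. Given two interactions with equal index, do this for both with a common $D$ and a common large $\ell$. Proposition 5.5 joins the two resulting valence-bond interactions.

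*A path preserves the index.* Along a gapped path, weak-$*$ limits of ground states are ground states. By uniqueness, $s\mapsto\omega_s$ is weak-$*$ continuous. By Lemma 2.1, the clustering constants are uniform.

Fix $s$. Apply Proposition 5.2 to $\omega_s$ with $\epsilon<10^{-3}$ and $\ell$ so large that $\eta(\ell)\le10^{-2}$. The same system satisfies the hypotheses of Proposition 5.3 for all $\omega_{s'}$ with $s'$ near $s$. So the index is locally constant, hence constant.

*Every index occurs.* By (F1), choose a finite-dimensional superfactor $R$ with the given index. Let it act by left multiplication on $W=R$, equipped with the trace inner product. Let $L$ be its graded commutant. By (F3), we may take $R_j=R$, $L_j=L$, $W_j=U_j=W$ and $\zeta_j=1$. Lemma 5.4 supplies the $v_j$ for large $\ell$.

By Lemma 5.1, $Q\in\mathcal G$, and its ground state has no correlations between $\mathcal A_{\le0}$ and $\mathcal A_{>\ell}$. Proposition 5.3 shows that it has the given index. ∎

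## 7. Proof of Theorem 2

Take $G=\langle z\rangle$, and let $K$ and $\alpha$ be as in (9). Put $h=\alpha(\Phi)$, normalized by $\varphi(h_j)=0$. Write $H_\Lambda=H_\Lambda(h)$, so that $H_\Lambda\ge\gamma q_\Lambda$.

If $h$ is coercive, (b) follows from Proposition 4.3, because Lemma 4.1 gives $\|\alpha(V)\|_{73}\le C\|V\|_{300}$. Clearly (b) implies (c). We show that (a) implies coercivity, and that (c) implies (a).

### 7.1 A weak bound from uniqueness

**Claim.** Assume (a). For every $\epsilon>0$ there is $M$ such that
$$N_Z\le\epsilon M\,H_Z\quad\text{for every interval $Z$ with }|Z|\le M.\tag{10}$$

*Proof.* Applying conditional expectations reduces the claim to $|Z|=M$. Suppose it fails for some $\epsilon$ and every $M$. Then $N_Z-\epsilon MH_Z$ has a positive eigenvalue for some $Z$ of length $M$. Choose a homogeneous unit eigenvector $b\Omega_0$, with $b\in\mathcal B_Z$. It is orthogonal to $\Omega_0$, so in this vector
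$$\gamma\le\langle H_Z\rangle<1/\epsilon,\qquad\langle N_Z\rangle>\epsilon\gamma M.$$

Put $b'=\alpha^{-1}(b)$ and $\psi=\omega(b'^*\cdot b')$. This is an even state. At least $\epsilon\gamma M/2$ values of $j$ satisfy $\psi(\alpha^{-1}(n_j))\ge\epsilon\gamma/2$, whereas $\omega(\alpha^{-1}(n_j))=0$. By Lemma 4.1 there is $r_0$, independent of $M$, such that for these $j$,
$$\big\|(\psi-\omega)|_{\mathcal A_{[j\ell-r_0,\,j\ell+r_0]}}\big\|\ge\epsilon\gamma/4.\tag{11}$$
Among these points $j\ell$, choose at least $c\sqrt M$ whose windows of radius $\sqrt M$ are so far apart that no term of $\Phi$ meets two of them.

An *operation* in a window is a finite family of homogeneous elements $a_k$ supported there, with $\sum a_k^*a_k=1$. Its energy change is
$$\sum_k\psi(a_k^*\delta_\Phi(a_k))=\sum_x\psi\Big(\sum_ka_k^*\Phi_xa_k-\Phi_x\Big).$$
The $\Phi_x$ are even, so energy changes add when operations in different windows are composed. No operation lowers the energy by more than $1/\epsilon$, because
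$$0\le\sum_k\omega\big((a_kb')^*\delta_\Phi(a_kb')\big)=\sum_k\psi(a_k^*\delta_\Phi(a_k))+\langle H_Z\rangle.$$
Hence in one of the windows, no operation lowers the energy by more than $O(M^{-1/2})$.

Translate the centre of this window to the origin, and pass to a subsequence as $M\to\infty$. The translates of $\Phi,\omega,\psi$ converge to some $\Phi',\omega',\psi'$. Here $\Phi'$ lies in the hull and $\omega'$ is a ground state of $\Phi'$. By (11), $\psi'\ne\omega'$. No local operation lowers the $\Phi'$-energy of $\psi'$.

The unitaries $e^{ity}$, for local even self-adjoint $y$, show that $\psi'(\delta_{\Phi'}(y))=0$. For a local homogeneous $a$, the operation $\{\sqrt t\,a,\sqrt{1-ta^*a}\}$ then gives $\psi'(a^*\delta_{\Phi'}(a))\ge0$ as $t\downarrow0$. Since $\psi'$ is even, this inequality holds for all local $a$. Thus $\psi'$ is a second ground state of $\Phi'$, contradicting (a). ∎

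### 7.2 From the weak bound to coercivity

We average over partitions, in the spirit of Knabe [K]. Fix $\Lambda$, and let $\mathcal J$ be the filter from the proof of Proposition 4.3 for $H_\Lambda$, with $g=\gamma$. Then
$$H_\Lambda=\mathcal J(H_\Lambda)=\sum_j\mathcal J(E_\Lambda h_j).$$
Each term annihilates $\Omega_0$. By Lemma 4.1, its norm $\|\cdot\|_{j,4}$ is bounded uniformly in $j$ and $\Lambda$. By (4),
$$H_\Lambda=\sum_{j,r}c_{j,r},\qquad c_{j,r}\in\mathcal B_{X_{j,r}},\qquad c_{j,r}\Omega_0=0,\qquad\|c_{j,r}\|\le C(1+r)^{-4},$$
where $X_{j,r}=\Lambda\cap[j-r,j+r]$.

Cut $\Lambda$ into cells $Z$ by a grid of spacing $M$. Note that $H_Z=E_Z(H_\Lambda)$. If $X_{j,r}$ lies in one cell, then $\sum_ZE_Z(c_{j,r})=c_{j,r}$. Otherwise
$$\sum_ZE_Z(c_{j,r})-c_{j,r}\le2\|c_{j,r}\|N_{X_{j,r}}.$$
The second case occurs for at most a fraction $2r/M$ of the $M$ grid positions. Since $\sum_rr(2r+1)(1+r)^{-4}<\infty$, averaging gives
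$$\operatorname{avg}\sum_ZH_Z\le H_\Lambda+\frac{C_1}MN_\Lambda,$$
with $C_1$ independent of $M$ and $\Lambda$.

Apply (10) with $\epsilon=1/(2C_1)$. Since $N_\Lambda=\sum_ZN_Z$, we obtain
$$N_\Lambda\le\epsilon MH_\Lambda+\tfrac12N_\Lambda.$$
So $h$ is coercive, and (a) implies (b).

### 7.3 Necessity

Assume (c). Let $K^F$ consist of the terms $K_j$ with $j$ in a finite set $F$. There is $t_0>0$, independent of $F$, such that $\Phi-tK^F$ has a unique gapped ground state for $0\le t\le t_0$.

Let $e(t)$ be the infimum of $\omega(a^*\delta_{\Phi-tK^F}(a))$ over local $a$ with $\omega(a)=0$ and $\omega(a^*a)=1$. It is continuous, and $e(0)\ge\gamma$. Since $K_j\Omega=0$, a zero of $e$ would make $\omega$ a gapless ground state of $\Phi-tK^F$. So $e(t_0)>0$. Letting $F\uparrow\mathbb Z$ and using (9),
$$H_\Lambda\ge t_0H_\Lambda(\alpha(K))\ge\tfrac12t_0N_\Lambda.\tag{12}$$

Let $\Phi'$ be in the hull. After translating $\Phi'$ and passing to a subsequence, we may assume that it is a limit of translates of $\Phi$ by multiples of $\ell$. Translate $\mathcal B_j$, $s_j$ and $\alpha^{\pm1}$ as well.

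The $\mathcal B_j$ and $s_j$ then range over compact sets. The translates of $\alpha^{\pm1}$ are uniformly almost local, so the images of any fixed local element form a precompact set. Along a further subsequence we obtain a limiting product frame and an automorphism $\alpha'$ which, together with its inverse, obeys the same locality bounds.

Inequality (12) passes to the limit, so $\alpha'(\Phi')$ is coercive. By Lemma 4.2, $\Phi'$ has a unique ground state. This proves (a). ∎

## References

* [AF] R. Alicki, M. Fannes, Continuity of quantum conditional information, *J. Phys. A* 37 (2004).
* [BH] F. Brandão, M. Horodecki, Exponential decay of correlations implies area law, *Commun. Math. Phys.* 333 (2015).
* [BHM] S. Bravyi, M. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, *J. Math. Phys.* 51 (2010).
* [BO] C. Bourne, Y. Ogata, The classification of symmetry protected topological phases of one-dimensional fermion systems, *Forum Math. Sigma* 9 (2021).
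* [BR] O. Bratteli, D. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer.
* [C] J. Cho, Realistic area-law bound on entanglement from exponentially decaying correlations, arXiv:1706.09379.
* [CGW] X. Chen, Z.-C. Gu, X.-G. Wen, Complete classification of one-dimensional gapped quantum phases in interacting spin systems, *Phys. Rev. B* 84 (2011).
* [DFC] W. De Roeck, M. Fraas, B. de O. Carvalho, Pure gapped ground states of spin chains are short-range entangled, arXiv:2511.14699.
* [DS] W. De Roeck, M. Salmhofer, Persistence of exponential decay and spectral gaps for interacting fermions, *Commun. Math. Phys.* 365 (2019).
* [FK] L. Fidkowski, A. Kitaev, Topological phases of fermions in one dimension, *Phys. Rev. B* 83 (2011).
* [H1] M. Hastings, An area law for one dimensional quantum systems, arXiv:0705.2024.
* [H2] M. Hastings, The stability of free Fermi Hamiltonians, *J. Math. Phys.* 60 (2019).
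* [HK] M. Hastings, T. Koma, Spectral gap and exponential decay of correlations, *Commun. Math. Phys.* 265 (2006).
* [HW] M. Hastings, X.-G. Wen, Quasiadiabatic continuation of quantum states, *Phys. Rev. B* 72 (2005).
* [K] S. Knabe, Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets, *J. Stat. Phys.* 52 (1988).
* [KSY] A. Kapustin, N. Sopenko, B. Yang, A classification of invertible phases of bosonic quantum lattice systems in one dimension, *J. Math. Phys.* 62 (2021).
* [M] T. Matsui, Boundedness of entanglement entropy and split property of quantum spin chains, *Rev. Math. Phys.* 25 (2013).
* [MS] A. Mazhar, J. Shapiro, The $\mathbb Z_2$-index of a pair of pure states and the topology of interacting 1D superconductors, arXiv:2608.28796.
* [MZ] S. Michalakis, J. Zwolak, Stability of frustration-free Hamiltonians, *Commun. Math. Phys.* 322 (2013).
* [NS] B. Nachtergaele, R. Sims, Lieb–Robinson bounds and the exponential clustering theorem, *Commun. Math. Phys.* 265 (2006).
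* [NSY1] B. Nachtergaele, R. Sims, A. Young, Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, *Contemp. Math.* 717 (2018).
* [NSY2] B. Nachtergaele, R. Sims, A. Young, Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems, arXiv:2102.07209.
* [O1] Y. Ogata, A class of asymmetric gapped Hamiltonians on quantum spin chains and its characterization III, arXiv:1606.05508.
* [O2] Y. Ogata, Classification of gapped ground state phases in quantum spin systems, arXiv:2110.04675.
* [O3] Y. Ogata, A classification of pure states on quantum spin chains satisfying the split property with on-site finite group symmetries, *Trans. Amer. Math. Soc. Ser. B* 8 (2021).
* [SPC] N. Schuch, D. Pérez-García, I. Cirac, Classifying quantum phases using matrix product states and projected entangled pair states, *Phys. Rev. B* 84 (2011).
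* [W] C. T. C. Wall, Graded Brauer groups, *J. Reine Angew. Math.* 213 (1964).
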